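\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\ind}{index}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\ev}{ev}
\newcommand{\red}{\mathrm{red}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
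\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{The localised equivariant index and the image of the assembly map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let a second countable, unimodular, locally compact group act properly and isometrically on a complete Riemannian manifold. We prove that the localised equivariant index of a Dirac operator whose curvature term is uniformly positive outside a cocompact set lies in the image of the Baum--Connes assembly map, for both the reduced and the maximal group $C^*$-algebra. The same holds for Callias-type operators. Invertibility at infinity alone is not enough: for a finitely generated group, every class in $K_0$ of the reduced group $C^*$-algebra is the localised index of a Dirac-type operator. This answers questions of Guo, Hochs and Mathai, and of Wang, Xie and Yu. As an application, the $L^2$- and Atiyah--Patodi--Singer rho invariants of a closed spin manifold with positive scalar curvature vanish whenever its fundamental group is torsion-free. The main tool is an equivariant enlargement of Riemannian metrics that almost preserves spectral lower bounds on scalar curvature.
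\end{abstract}

\tableofcontents

\section{Introduction}

\subsection*{Background}

Let a locally compact group $G$ act properly and isometrically on a complete Riemannian manifold $M$, and let $D$ be an equivariant elliptic operator on $M$. If $M/G$ is compact, then the index of $D$ is a value of the \emph{assembly map} \cite{BCH}
\[
\mu_G\colon RK_*^G(\underline{E}G)\to K_*(C^*(G)).
\]
Building on work of Roe \cite{Roe}, Guo, Hochs and Mathai \cite{GHM1} constructed a \emph{localised index} $\ind_G^{\loc}(D)\in K_*(C^*_{\red}(G))$ under the weaker assumption that $D$ is invertible outside a cocompact set. A maximal version was given in \cite{GHM2}. Theorem 4.2 and Corollary 4.3 in \cite{GHM1} identify this index with the Callias index of \cite{Guo} and, in the cocompact case, with the assembly map. Three kinds of operators are singled out there: Callias-type operators, Dirac operators with positive curvature at infinity, and operators on manifolds with cylindrical ends. Subsection 4.3 of \cite{GHM1} raises the question whether the localised index always lies in the image of $\mu_G$.

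Two partial answers are known. The index theorem in \cite{GHM3} gives a positive answer for Callias-type operators that have a particular block form and satisfy $\Phi^2\geq\|\tilde D\Phi+\Phi\tilde D\|+C$ at infinity, where $\Phi$ is the potential. Wang, Xie and Yu \cite{WXY} ask the question for a compact spin manifold with positive scalar curvature on its boundary. They answer it positively if the fundamental group satisfies the Bost conjecture and the scalar curvature exceeds a threshold determined by the growth rate of that group.

One cannot appeal to surjectivity of $\mu_G$ here. This fails for the maximal algebra of an infinite discrete group with property (T), and it is now known to fail for the reduced algebra as well \cite{OA-BC,Yu}.

\subsection*{Results}

We answer the question for all three kinds of operators. We prove:
\begin{enumerate}
\item that the localised index lies in the image of $\mu_G$ for Dirac operators with positive curvature at infinity and for Callias-type operators, with no conjecture assumed for $G$ and no threshold on the curvature (Theorem \ref{thm main});
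\item that for finitely generated $G$, operators on manifolds with cylindrical ends realise all of $K_0(C^*_{\red}(G))$, so that the answer in general is negative (Theorem \ref{thm real} and Corollary \ref{cor neg});
\item a positive answer to the question of Wang, Xie and Yu, and the vanishing of rho invariants of metrics of positive scalar curvature for all torsion-free fundamental groups (Corollaries \ref{cor bdry} and \ref{cor rho});
\item an equivariant deformation theorem for Riemannian metrics (Theorem \ref{thm def}), on which the curvature case of the first result rests.
\end{enumerate}
As in \cite{GHM1}, groups are unimodular and $K$-theory is complex. We also assume that groups are second countable.

\subsection*{Enlarging metrics equivariantly}

The strategy is to enlarge the metric, keeping a spectral lower bound on scalar curvature, until a map to a cocompact proper $G$-space becomes almost constant. Enlargements that nearly preserve scalar curvature bounds were introduced in the OpenAI preprints on inessentiality and Urysohn width \cite{OA-in,OA-width}. Ma, Wang, Xie, Yu and Zhu \cite{MWXYZ} used them to prove that the Dirac class of a closed spin manifold with positive scalar curvature vanishes in $KO_*^{\Gamma}(\underline E\Gamma)$, where $\Gamma$ is the fundamental group. They solve mean curvature equations one coordinate at a time, on a family of copies of the universal cover over an auxiliary parameter space.

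To follow a nonzero class in $K_*(C^*(G))$, we need a deformation that is $G$-invariant on $M$ itself, and we construct it differently. The gradient of Perelman's $\lambda$-functional \cite{Perelman} is minus a weighted Ricci tensor. Hence either some bounded enlargement of the metric increases $\lambda$ at a definite rate, or that tensor satisfies a lower bound up to a small error in $L^1$. In the second case, Bochner's formula produces the almost constant maps we want. A Ricci--DeTurck flow with small diffusion turns this infinitesimal alternative into a deformation of uniform size.

Several ingredients have well-known sources. The functional we use is that of List's extended Ricci flow \cite{List}. Ricci--DeTurck flow near a background metric is studied in \cite{Simon,KL}, and was applied to scalar curvature bounds by Bamler \cite{Bamler}. Gradient estimates along super Ricci flows go back to \cite{MT}. Lemma \ref{lem BL} is a stable form of the Brascamp--Lieb inequality \cite{BL}, and the equation in Lemma \ref{lem pde} is a relative of the mean curvature equation in \cite{MWXYZ}.

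\subsection*{Outline of this paper}

Section \ref{sec prelim} contains preliminaries, and Section \ref{sec results} the statements of the results. In Section \ref{sec fns} we construct functions with small gradients from approximate Ricci bounds. These are used in Section \ref{sec def} to prove the deformation theorem. The main theorem is proved in Section \ref{sec main}. The realisation theorem and the application to rho invariants are proved in Section \ref{sec appl}.

\section{Weighted curvature and the localised index}\label{sec prelim}

Throughout, $G$ is a second countable, unimodular, locally compact group, acting properly and isometrically on a complete Riemannian manifold $M$ of dimension $n$. Invariant means $G$-invariant. We write $R_g$ and $dv_g$ for the scalar curvature and volume density of a metric $g$, and $\Delta=\dv\operatorname{grad}$. Paths of invariant metrics are continuous in the $C^\infty$ topology.

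\subsection{Averages and weights}

For a function $f$ on $M$, put $\Av(f)(x)=\int_Gf(\gamma^{-1}x)\,d\gamma$. Tensors are averaged in the same way. In this subsection $M/G$ is compact. A \emph{cutoff function} is a nonnegative $c\in C_c^\infty(M)$ with $\Av(c^2)=1$. The integral of an invariant density $m$ is $\int_{M/G}m:=\int_Mc^2m$. By unimodularity,
\begin{equation}\label{eq unfold}
\int_Mf\,m=\int_{M/G}\Av(f)\,m .
\end{equation}
It follows that the divergence theorem holds on $M/G$ for invariant vector fields. Sobolev norms of invariant tensors are taken over a fixed large compact set. Elliptic and parabolic theory for invariant tensors is then the same as on a closed manifold.

A \emph{weight} is a smooth, positive, invariant density $m$ with $\int_{M/G}m=1$. By \eqref{eq unfold}, the $m$-measure of a compact set is bounded independently of the weight $m$. If $m=\phi^2dv_g$, we set $\Ric_m=\Ric_g-2\nabla^2\log\phi$. For an invariant symmetric $2$-tensor $T$, the \emph{defect}
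\[
\df_T(g,m)=\int_{M/G}\tr_g\bigl((T-\Ric_m)_+\bigr)\,m
\]
measures the failure of the inequality $\Ric_m\geq T$. The positive part is taken with respect to $g$.

For a smooth invariant function $\sigma$, let
\[
\lambda(g,\sigma)=\inf\Bigl\{\int_{M/G}\bigl(4|d\phi|_g^2+(R_g-\sigma)\phi^2\bigr)dv_g;\ \phi\text{ invariant},\ \int_{M/G}\phi^2dv_g=1\Bigr\}.
\]
If $M$ is connected, this is a simple eigenvalue of $-4\Delta+R_g-\sigma$ on invariant functions. Its positive normalised eigenfunction $\phi$ defines the \emph{ground state weight} $m=\phi^2dv_g$. Perelman's first variation formula \cite[Section 1]{Perelman} gives
\begin{equation}\label{eq var}
\frac{d}{dt}\lambda(g_t,\sigma_t)=-\int_{M/G}\bigl(\langle\Ric_m,\partial_tg\rangle+\partial_t\sigma\bigr)\,m .
\end{equation}

\subsection{Dirac operators}

Let $E\to M$ be an equivariant Hermitian Clifford module, graded or ungraded, with Clifford action $\cl$. A \emph{Dirac operator} is the operator $D$ associated to an invariant Clifford connection $\nabla$. It satisfies
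\[
D^2=\nabla^*\nabla+\cR,\qquad \cR=\tfrac14R_g+\sum_{i<j}\cl(e_i)\cl(e_j)\,\Omega(e_i,e_j),
\]
where the twisting curvature $\Omega$ commutes with the Clifford action. A \emph{Dirac-type operator} is a Dirac operator plus a smooth, invariant, Hermitian endomorphism. In the graded case these operators are odd.

Let $C^*(G)$ be the reduced or maximal group $C^*$-algebra. Let $\cE$ be the Hilbert $C^*(G)$-module obtained by completing $\Gamma_c^\infty(E)$ in the inner product $\langle s,s'\rangle(\gamma)=(s,\gamma s')_{L^2}$. A Dirac-type operator $D$ is regular and essentially self-adjoint on $\cE$. If $f\in C_0(\R)$ and $\theta$ is a smooth, invariant, cocompactly supported function, then $\theta f(D)\in\cK(\cE)$. These standard facts follow from finite propagation speed; compare \cite{Guo,GHM2}. For an invariant function $r$, we write $D^2\geq r$ if $\langle Ds,Ds\rangle\geq\langle s,rs\rangle$ for all $s\in\Gamma_c^\infty(E)$. We say that this holds \emph{on} a set $W$ if it holds for all $s$ that vanish outside $W$.

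Let $D$ be a Dirac operator for $g$, and let $g'$ be another invariant metric. The positive isometry $(TM,g')\to(TM,g)$ makes $E$ a Clifford module for $g'$. Locally, $E$ is built from spinor bundles tensored with twisting bundles. Keeping the connections on the latter, we obtain a Dirac operator $D_{g'}$ with the same $\Omega$. We transfer it to $\cE$ by multiplying by $(dv_{g'}/dv_g)^{1/2}$. If $M/G$ is compact, its resolvent depends norm continuously on $g'$.

\begin{lemma}\label{lem Lich}
Suppose that $M/G$ is compact. Let $-\tau(x)$ be the lowest eigenvalue of $\cR-R_g/4$ at $x$. If $g'\geq\varrho^{-2}g$ for a positive invariant function $\varrho$, and $\lambda(g',\sigma)\geq0$, then
\[
D_{g'}^2\geq\sigma/4-\varrho^2\tau.
\]
\end{lemma}
\begin{proof}
Choose a $g$-orthonormal frame that diagonalises $g'$. The twisting term of $D_{g'}^2$ is
\[
\varrho^2\sum_{i<j}b_ib_j\cl(e_i)\cl(e_j)\,\Omega(e_i,e_j),\qquad 0<b_i\leq1.
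\]
The sum is affine in each $b_i$, so it is a convex combination of its values at $b\in\{\pm1\}^n$. Conjugation by $\cl(e_i)$ changes the sign of $b_i$. So these values are all unitarily conjugate to $\cR-R_g/4$, and the twisting term is at least $-\varrho^2\tau$. If $\phi$ is the positive eigenfunction on a component of $M$, with eigenvalue $\lambda\geq0$, then
\[
4\nabla^*\nabla+R_{g'}-\sigma-\lambda=4(\nabla-d\log\phi)^*(\nabla-d\log\phi).
\]
The claim follows.
\end{proof}

\subsection{The localised index}

Fix a smooth, odd, nondecreasing function $b$ with $b=1$ on $[1/2,\infty)$, and put $\vartheta=-e^{\pi ib}-1$. Then $\vartheta$ is supported in $[-1/2,1/2]$, and $|1+\vartheta|=1$.

Let $a$ be a compact operator on a Hilbert $C^*(G)$-module, with $1+a$ invertible. In the ungraded case, it defines $[1+a]\in K_1(C^*(G))$. If there is a grading operator $\iota$, we require $\iota a\iota=a^*$. Then $[1+a]\in K_0(C^*(G))$ denotes the difference of the negative spectral projections of $\iota(1+a)$ and $\iota$.

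Suppose that $D$ is \emph{invertible at infinity}: $D^2$ has a positive lower bound on the complement of a closed, invariant, cocompact set. After rescaling we may take this bound to be $1$. Lemma \ref{lem cut}(b) below, applied to slowly varying functions $\theta$, shows that $\vartheta(D)$ is compact. The \emph{localised index} is
\[
\ind_G^{\loc}(D)=[1+\vartheta(D)]\quad\in K_*(C^*(G)).
\]
This is the image of the class of $b(D)$ under the boundary map. So for the reduced algebra it is the index of \cite{GHM1}, by the identifications in Subsection 6.2 there. The maximal index maps to the reduced one.

For a smooth function $\theta$, with $\theta$ and $d\theta$ bounded, write $\langle\theta\rangle_D=\bigl\||d\theta|(D+i)^{-1}\bigr\|$.

\begin{lemma}\label{lem cut}
Let $\theta$ be invariant and let $f\in C_c^\infty(\R)$. The constants $C_f$ below depend only on $f$.
\begin{enumerate}
\item[(a)] Let $D'$ be regular and self-adjoint on a Hilbert module $\cE'$. Let $S\colon\cE\to\cE'$ be adjointable and map $\Gamma_c^\infty(E)$ into the domain of $D'$, with $S'=D'S-SD$ bounded. Then
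\[
\|f(D')S-Sf(D)\|\leq C_f\|S'(D+i)^{-1}\|.
\]
In particular, $\|[f(D),\theta]\|\leq C_f\langle\theta\rangle_D$.
\item[(b)] If $\supp f\subset[-1/2,1/2]$ and $D^2\geq1$ on $\{\theta\neq0\}$, then $\|\theta f(D)\|\leq C_f\langle\theta\rangle_D$.
\item[(c)] There is a $\delta_0>0$, depending only on $\vartheta$, with the following property. Call $\theta$ \emph{adapted} to $D$ if $0\leq\theta\leq1$, $\langle\theta\rangle_D\leq\delta_0$, and $D^2\geq1$ on $\{0<\theta<1\}$. If $\theta$ is adapted and $J$ is an even adjointable operator with $J^*J=\theta$, then $1+J\vartheta(D)J^*$ has an inverse of norm at most $5$.
\item[(d)] Suppose that $\vartheta(D)$ is compact. If $J_0,J_1$ are as in (c), and all convex combinations of $J_0^*J_0$ and $J_1^*J_1$ are adapted, then $[1+J_0\vartheta(D)J_0^*]=[1+J_1\vartheta(D)J_1^*]$.
\end{enumerate}
On $L^2(E)$, the estimates for $\theta$ in (a) and (b) also hold if $\theta$ is not invariant.
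\end{lemma}
\begin{proof}
For (a), insert
\[
(D'-z)^{-1}S-S(D-z)^{-1}=-(D'-z)^{-1}S'(D-z)^{-1}
\]
in the Helffer--Sj\"ostrand formula. For (b), note that
\[
\|\theta f(D)\|\leq\|D\theta f(D)\|\leq\|[D,\theta]f(D)\|+\tfrac12\|\theta f(D)\|.
\]
For (c), we have $\vartheta+\bar\vartheta=-|\vartheta|^2$. By (a), both products of $1+\theta\vartheta(D)$ with its adjoint equal $1-\theta(1-\theta)|\vartheta|^2(D)+O(\delta_0)$. By (b), this is $1+O(\delta_0)$. So $1+\theta\vartheta(D)$ has an inverse of norm at most $2$ if $\delta_0$ is small. The required inverse is $1-J\vartheta(D)(1+\theta\vartheta(D))^{-1}J^*$. For (d), apply (c) to the path $(J_0\cos s,J_1\sin s)$ of operators into the direct sum of the two targets.
\end{proof}

\subsection{The assembly map}\label{sec ass}

We use the $E$-theoretic description of $\mu_G$ \cite{GHT,HG}. It agrees with the one in \cite{BCH}, because equivariant $KK$-theory and $E$-theory coincide on $C_0(Y)$ for proper cocompact $Y$; see the appendix of \cite{KS}. The statement we need is the following.

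Let $\cS=C_0(-1/2,1/2)$, graded by even and odd functions in the graded case. Let $Y$ be a second countable, locally compact, proper, cocompact $G$-space, and $H$ a separable Hilbert $G$-space. An equivariant asymptotic morphism $\alpha_t\colon\cS\otimes C_0(Y)\to\cK(H)$, graded if $H$ is, defines a class $[\alpha]\in RK_*^G(\underline EG)$. Choose $\fc\in C_c(Y)$ with $\fc\geq0$ and $\Av(\fc^2)=1$. Then for large $t$, up to a universal sign,
\begin{equation}\label{eq mu}
\mu_G[\alpha]=[1+a_t].
\end{equation}
Here $a_t\in\cK(H)\rtimes_{\max}G=\cK(H\otimes C^*_{\max}(G))$ is any family asymptotic to $\gamma\mapsto\alpha_t(\vartheta\otimes(\fc\cdot\gamma\fc))$, with $\iota a_t\iota=a_t^*$ in the graded case. The reduced assembly map is the composition of the maximal one with the map induced by $C^*_{\max}(G)\to C^*_{\red}(G)$.

\section{Results}\label{sec results}

\subsection{The image of the localised index}

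\begin{theorem}\label{thm main}
Let $Z\subset M$ be closed, invariant and cocompact, and let $\kappa>0$. Suppose that one of the following holds.
\begin{enumerate}
\item $D$ is a Dirac operator, and $\cR\geq\kappa$ outside $Z$.
\item $D=\tilde D+\Phi$ is of Callias type. That is, $\tilde D$ is a Dirac-type operator, $\Phi$ is an invariant Hermitian endomorphism (odd in the graded case), $\tilde D\Phi+\Phi\tilde D$ has order zero, and $\tilde D\Phi+\Phi\tilde D+\Phi^2\geq\kappa$ outside $Z$.
\end{enumerate}
Then $\ind_G^{\loc}(D)$ lies in the image of $\mu_G$, for both the maximal and the reduced group $C^*$-algebra.
\end{theorem}

No assumption is made on the geometry of $M$ at infinity, and the action need not be free. Both conditions in the theorem are pointwise. They cannot be replaced by invertibility at infinity.

\begin{theorem}\label{thm real}
Let $\Gamma$ be a finitely generated discrete group. Every element of $K_0(C^*_{\red}(\Gamma))$ is the localised index of a graded Dirac-type operator on $X\times\R$, where $X$ is a Galois $\Gamma$-cover of a closed surface. The operator is invertible at infinity and translation invariant on both ends.
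\end{theorem}

So for such a group, all localised indices in degree zero lie in the image of the reduced assembly map if and only if that map is surjective in degree zero. By \cite{OA-BC}, and also \cite[Corollary 1.2]{Yu}, there is a finitely generated group for which it is not.

\begin{corollary}\label{cor neg}
There are a finitely generated group $\Gamma$ and a $\Gamma$-equivariant Dirac-type operator on a three-manifold, invertible at infinity, whose reduced localised index is not in the image of $\mu_\Gamma$.
\end{corollary}

\subsection{Positive scalar curvature}

Applying Theorem \ref{thm main} to the universal cover, with cylindrical ends attached, answers the question in \cite{WXY}.

\begin{corollary}\label{cor bdry}
Let $W$ be a compact connected spin manifold whose metric is a product and has positive scalar curvature near $\partial W$. Then the higher index of its Dirac operator lies in the image of the maximal, and of the reduced, assembly map for $\pi_1(W)$.
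\end{corollary}

In even dimensions, the von Neumann trace of this index is therefore rational, by L\"uck's theorem \cite{Lueck}. The next result was proved by Piazza and Schick \cite{PS} under the assumption that the maximal assembly map is bijective.

\begin{corollary}\label{cor rho}
Let $N$ be a closed, connected, odd-dimensional spin manifold with positive scalar curvature and torsion-free fundamental group. Let $\alpha$ be a finite-dimensional unitary representation of $\pi_1(N)$. Then the ordinary, $L^2$- and twisted eta invariants of the Dirac operator satisfy
\[
\eta(N)=\eta_{(2)}(N)=\eta_\alpha(N)/\dim\alpha .
\]
\end{corollary}

\subsection{The deformation theorem}

A function $w\in C_c^\infty(M)$ defines an equivariant map $F\colon M\to L^2(G)$ by $F(x)(\gamma)=w(\gamma^{-1}x)$. We have $|F|^2=\Av(w^2)$ and $|dF|^2=\Av|dw|^2$. In a spectral sense, the following theorem produces such maps with arbitrarily small derivatives that stay close to a fixed map.

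\begin{theorem}\label{thm def}
Suppose that $M/G$ is compact, and that $\lambda(g_0,\sigma)\geq0$ for an invariant metric $g_0$ and a smooth invariant function $\sigma$. Let $\eps,B>0$. Let $\chi\colon M\to[0,1]$ be smooth and invariant, with $|d\chi|_{g_0}^2\leq10^{-4}\eps^2/(nB)$. Then there are a cutoff function $c$, a path of invariant metrics $g_t\geq g_0$ for $t\geq0$ starting at $g_0$, a continuous path $w_t\in C_c^\infty(M)$ for $t\geq1$, and numbers $A_t\to\infty$, such that
\begin{align*}
\lambda(g_t,\sigma)&\geq-\eps&&\text{for }t\geq0,\\
\lambda\Bigl(g_t,\ \sigma+\Av\bigl(A_t|dw_t|_{g_t}^2+B(w_t-\chi c)^2\bigr)\Bigr)&\geq-\eps&&\text{for }t\geq1.
\end{align*}
\end{theorem}

\section{Functions with small gradients}\label{sec fns}

In this section $M$ is connected, $M/G$ is compact, and $g_0$ is a fixed invariant metric. We consider invariant metrics $g\geq g_0$, weights $m$, and a smooth invariant tensor $T\geq0$. Unless indicated otherwise, integrals and $L^2$-norms are taken over $M$ with respect to $m$, pointwise norms refer to $g$, and $\dv$ is the divergence with respect to $m$. It is essential that the numbers $\eta$ below do not depend on $g$ and $m$.

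\subsection{A Bochner inequality}

The defect is only small in $L^1$, so we can only test it against bounded vector fields. These come from an equation with a truncated flux.

\begin{lemma}\label{lem pde}
Let $f\in C_c^\infty(M)$ be nonnegative, and let $0<s<1/4$ and $\kappa,\eps>0$. There is an $\eta>0$ with the following property. If $g\geq g_0$ and $\df_T(g,m)<\eta$, then there are a smooth function $u\in H^2(M)$ and a smooth vector field $X\in H^1$, pointwise a positive multiple of $\nabla u$, such that:
\begin{enumerate}
\item[(a)] $\dv X=\kappa(u-f)$, $0\leq u\leq\max f$ and $\|u\|\leq\|f\|$;
\item[(b)] $X=X'+X''$ with $|X'|\leq3$ and $\|X''\|\leq\eps$, and $|X|\geq\min(|du|,2)$ where $|du|\geq2s$;
\item[(c)] for every smooth nondecreasing $\omega\colon[0,\infty)\to[0,1]$ that is constant near $0$,
\[
\int\omega(|du|)\Bigl(T(X,X)+\one_{\{2s\leq|du|\leq2\}}|\nabla^2u|^2+\kappa X(u-f)\Bigr)\leq\eps .
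\]
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a smooth nondecreasing function $\psi$ with $\psi(t)\leq t$, equal to $0$ on $[0,s]$, to $t$ on $[2s,2]$, and to $3$ on $[4,\infty)$. Let $\Psi(t)=\int_0^t\psi$. For $\delta>0$, let $u$ minimise
\[
\int\Psi(|du|)+\frac\delta2|du|^2+\frac\kappa2(u-f)^2
\]
on $H^1(M)$. Truncation shows that $0\leq u\leq\max f$. The Euler--Lagrange equation is $\dv X=\kappa(u-f)$, where
\[
X=X'+X'',\qquad X'=\psi(|du|)\frac{\nabla u}{|du|},\qquad X''=\delta\nabla u.
\]
The integrand is smooth and uniformly convex in $du$, with bounded Hessian. So $u$ is smooth. Since $g$ and $m$ are invariant, the local $H^2$-estimates are uniform, and $u\in H^2(M)$. Testing the equation with $u$ gives $\|u\|\leq\|f\|$ and $\delta\|du\|^2\leq\kappa\|f\|^2$. Hence $\|X''\|^2=O(\delta)$. We will choose $\delta$ last, so constants in $O(\delta)$ may depend on $g$ and $m$.

Choose $\bar f\in C_c^\infty(M)$ with $\bar f\geq f$ and $|d\bar f|_{g_0}\leq s/2$. Testing with $(u-\bar f)_+$ gives $\int_{\{u>\bar f\}}X(u-\bar f)\leq0$. Pointwise,
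\[
X'(u-\bar f)\geq\tfrac12|X'|^2,\qquad X''(u-\bar f)\geq-\tfrac\delta4|d\bar f|^2.
\]
Outside $\supp\bar f$, either $u>\bar f$, or $u=0$ and $du=0$. So $\int_{M\setminus\supp\bar f}|X'|^2=O(\delta)$. The function $\beta=\tr_g(T-\Ric_m)_+$ is bounded and invariant. By \eqref{eq unfold}, we obtain
\begin{equation}\label{eq beta}
\int\beta|X|^2\leq18\int_{\supp\bar f}\beta+O(\delta)\leq C\eta+O(\delta),
\end{equation}
where $C$ depends only on $\supp\bar f$.

We now use the identity
\[
\dv(\nabla_XX)=X(\dv X)+\tr\bigl((\nabla X)^2\bigr)+\Ric_m(X,X).
\]
Here $\nabla X=H\circ\nabla^2u$, where $H$ is symmetric, with positive eigenvalues $\psi'(|du|)+\delta$ and $\psi(|du|)/|du|+\delta$. Hence $\tr((\nabla X)^2)=|H^{1/2}\nabla^2u\,H^{1/2}|^2$. This is nonnegative, and at least $|\nabla^2u|^2$ where $2s\leq|du|\leq2$. Also, $\nabla_XX=|X|\,H\nabla|du|$ where $du\neq0$, so the derivative of $\omega(|du|)$ along $\nabla_XX$ is nonnegative.

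The field $\nabla_XX$ and all terms in the identity are integrable. Integration by parts, using functions that increase to $1$ with gradients tending to $0$, gives $\int\omega(|du|)\dv(\nabla_XX)\leq0$. Since $\Ric_m\geq T-\beta g$, the integral in (c) is at most \eqref{eq beta}. Take $\eta=\eps/(2C)$, and then $\delta$ small.
\end{proof}

\subsection{Slowly varying cutoff functions}

\begin{lemma}\label{lem Reiter}
Let $\eps_0,\theta>0$ and $T=\eps_0g_0$. There is an $\eta>0$ such that, whenever $g\geq g_0$ and $\df_T(g,m)<\eta$, there is a cutoff function $w$ with $\|dw\|^2\leq\theta$.
\end{lemma}
\begin{proof}
Let $\ell$ be the $g_0$-distance from a base point. Since $g_0$ has at most exponential volume growth, there is a $K\geq1$ such that $\varpi=e^{-K\ell}$ has bounded average. Thus $\int\varpi\leq C$ and $m\{\ell\leq r\}\leq Ce^{Kr}$, for all weights $m$.

Fix $s\in(0,1/4)$ with $128s^2<\theta$, and put $\kappa=2\eps_0s^2/K^2$. For large $r$, choose a smooth $f\geq0$ supported in $\{\ell\leq r\}$, with
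\[
|f-K(r-\ell)_+|\leq1,\qquad|df|_{g_0}\leq2K.
\]
Apply Lemma \ref{lem pde} with $\eps=e^{-Kr}$. In this proof, constants $C$ are independent of $r$, $g$ and $m$, and $o(1)$ refers to $r\to\infty$, uniformly in $g$ and $m$.

We first show that $du$ is small outside a negligible set. We have
\[
T(X,X)-\kappa X(f)\geq\eps_0|X|_{g_0}^2-2\kappa K|X|_{g_0}\geq-2\kappa s^2,
\]
while $X(u)\geq4s^2$ where $|du|\geq2s$. Take $\omega=0$ on $[0,2s]$ and $\omega=1$ on $[3s,\infty)$ in Lemma \ref{lem pde}(c). This gives
\[
\int_{\{3s\leq|du|\leq2\}}|\nabla^2u|^2+2\kappa s^2\,m\{|du|\geq3s\}\leq\eps.
\]
Let $\zeta$ be a smooth function of $|du|$ with values in $[0,1]$, equal to $1$ if $|du|\leq3s$ and to $0$ if $|du|\geq4s$. Then
\begin{equation}\label{eq zeta}
\|d\zeta\|^2+m\{\zeta\neq1\}\leq Ce^{-Kr}.
\end{equation}

Next, test the equation with $(u-f)\varpi$. Using Lemma \ref{lem pde}(b) and $|u-f|\leq Kr+1$, we get
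\[
\kappa\int(u-f)^2\varpi\leq\int|X|\bigl(2K+K|u-f|\bigr)\varpi\leq C+C\int|u-f|\varpi .
\]
Hence
\begin{equation}\label{eq near}
\int(u-f)^2\varpi\leq C.
\end{equation}

Put $v=e^{-3Kr/4}\zeta\cdot(\cosh u-1)$. Since $\sinh u\leq\cosh u-1+u$,
\[
|dv|\leq4sv+4se^{-3Kr/4}u+e^{Kr/4+1}|d\zeta|.
\]
We have $\|u\|^2\leq\|f\|^2\leq Cr^2e^{Kr}$. With \eqref{eq zeta}, this shows that the last two terms are $o(1)$ in $L^2$. Fix a cutoff function $c$. After multiplying $v$ by a sufficiently slowly varying, compactly supported function equal to $1$ on $\supp c$, we may assume that $v\in C_c^\infty(M)$ and
\begin{equation}\label{eq dv}
|dv|^2\leq64s^2v^2+h,\qquad h\geq0,\qquad\int h=o(1).
\end{equation}

Let $N\subset\supp c$ be the set where $\zeta\neq1$ or $|u-f|>Kr/8$. By \eqref{eq zeta} and \eqref{eq near}, $m(N)=o(1)$. On $\supp c\setminus N$ we have $v\geq e^{Kr/8}/C$. So $\Av(v^2)\geq e^{Kr/4}/C$ wherever $\Av(c^2\one_N)\leq1/2$. By Markov's inequality and \eqref{eq unfold},
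\[
\int_{M/G}\frac{m}{1+\Av(v^2)}=o(1).
\]
Define the cutoff function $w=(v+c)/\Av((v+c)^2)^{1/2}$. The radial projection onto the unit sphere in $L^2(G)$ has derivative of norm $1/|F|$ at $F$. Therefore
\[
\Av|dw|^2\leq\frac{2\Av|dv|^2+2\Av|dc|_{g_0}^2}{1+\Av(v^2)}.
\]
By \eqref{eq dv}, $\|dw\|^2\leq128s^2+o(1)$. It remains to fix a large $r$.
\end{proof}

\subsection{Improving a given function}

\begin{lemma}\label{lem BL}
Let $f\in C_c^\infty(M)$ be nonnegative, let $a,\theta>0$, and let $T=a\Av(df\otimes df)$. There is an $\eta>0$ such that, whenever $g\geq g_0$ and $\df_T(g,m)<\eta$, there is a nonnegative $w\in C_c^\infty(M)$ with
\[
\|dw\|^2\leq\theta,\qquad\|w-f\|^2\leq3n/a .
\]
\end{lemma}
\begin{proof}
Put $b=\sqrt{n/a}$. Apply Lemma \ref{lem pde} with $s=\kappa$ small and $\eps=\kappa^2b^2$. Let $y=\|u-f\|$. The equation gives $\int X(f-u)=\kappa y^2$. So, with $\omega=1$,
\begin{equation}\label{eq BL}
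\int T(X,X)+\int_{\{2s\leq|du|\leq2\}}|\nabla^2u|^2\leq\kappa^2(y^2+b^2).
\end{equation}

For almost every $x\in M$, the kernel $(\gamma,\gamma')\mapsto d(\gamma f)_x\bigl((\gamma'_*X)_x\bigr)$ defines an operator on $L^2(G)$. It factors through $T_xM$, so its rank is at most $n$. Its trace is $\Av(X(f))(x)$, and the square of its Hilbert--Schmidt norm is $a^{-1}\Av(T(X,X))(x)$. By the Cauchy--Schwarz inequality and \eqref{eq unfold},
\[
\kappa y^2+\int X(u)=\int X(f)\leq b\Bigl(\int T(X,X)\Bigr)^{1/2}\leq\kappa b\sqrt{y^2+b^2}.
\]
It follows that $y^2\leq2b^2$ and $\int X(u)\leq2\kappa b^2$, and that the right-hand side of \eqref{eq BL} is at most $3\kappa^2b^2$.

Let $\zeta$ be a smooth function of $|du|$ with values in $[0,1]$, equal to $1$ if $|du|\leq1$ and to $0$ if $|du|\geq2$. Let $h(t)=\sqrt{t^2+s}-\sqrt s$ and $w=\zeta\,h(u)$. For $t\geq0$, we have $h'(t)\leq\min(1,t/\sqrt s)$ and $0\leq t-h(t)\leq\min(t,\sqrt s)$. Splitting the first integral at $|du|=2s$, we find that
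\[
\|\zeta\,d(h(u))\|^2\leq\int X(u)+4s\|u\|^2=O(\kappa),\qquad\|h(u)\,d\zeta\|^2=O(\kappa^2).
\]
Moreover $m\{\zeta\neq1\}\leq\int X(u)=O(\kappa)$, and hence
\[
\|w-f\|\leq\|h(u)-h(f)\|+\|h(f)-f\|+\|(1-\zeta)f\|\leq\sqrt2\,b+O(\sqrt\kappa).
\]
The implied constants depend only on $f$ and $a$. Choose $\kappa$ so small that both required inequalities hold strictly. Then cut off $w\in H^1(M)$ to compact support.
\end{proof}

\section{Proof of the deformation theorem}\label{sec def}

We continue to assume that $M/G$ is compact and, until Subsection \ref{sec iter}, that $M$ is connected. In this section, integrals of invariant densities are over $M/G$. We put $q=n+3$.

\subsection{A forced Ricci--DeTurck flow}

Let $\bar g$ be an invariant metric. Bars will indicate objects associated with it. For another metric $g$, let $W^l=g^{ij}(\Gamma_{ij}^l-\bar\Gamma_{ij}^l)$ be the DeTurck vector field. For constants $\nu,C_1>0$, consider the equation
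\begin{equation}\label{eq flow}
\partial_tg=\nu\bigl(-2\Ric_g+\mathcal L_Wg+C_1g\bigr)+k_t,\qquad g|_{t=0}=\bar g .
\end{equation}
Write $\square=\partial_t-\nu g^{ij}\bar\nabla_i\bar\nabla_j$. On functions, $\square=\partial_t-\nu(\Delta_g+W)$. The point of the next lemma is that $\rho$ does not depend on $\bar g$.

\begin{lemma}\label{lem flow}
There is a $\rho=\rho(n)>0$ with the following property. For every $\bar g$ there is a $C_1$ such that, for all small $\nu$ and all smooth invariant tensors $0\leq k_t\leq\rho\bar g$ that are piecewise constant in $t$, equation \eqref{eq flow} has an invariant solution on $[0,1]$. Its restriction to $[0,t]$ depends only on the restriction of $k$, and the following hold.
\begin{enumerate}
\item[(a)] We have $\bar g\leq g_t\leq2\bar g$ and $\int_0^1\|g_t\|_{W^{2,q}}^q\,dt\leq C(\bar g,\nu)$. If $k_t$ takes values in a fixed finite set, then all spatial derivatives of $g_t$ are bounded independently of the switching times.
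\item[(b)] The solution operators $P_{t,s}$ of $\square$ on bounded functions are equivariant Markov operators. If $f$ has bounded derivatives, then $|dP_{t,s}f|_{g_t}\leq P_{t,s}|df|_{g_s}$.
\item[(c)] Let $\sigma$ and $T\geq0$ be smooth, invariant and independent of $t$. Let $v_t$ be invariant, with $\square v=U_t$. Put $\sigma_t=\sigma+\tr_{g_t}T+v_t$, and let $m$ be the ground state weight of $(g_t,\sigma_t)$. Then
\[
\frac d{dt}\lambda(g_t,\sigma_t)\geq\nu\int|\Ric_m|^2m+\int\bigl(\langle T-\Ric_m,k_t\rangle-U_t\bigr)m-C(\bar g,\sigma,T)\sqrt\nu .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Put $g'=\bar g/\nu$ and $h=(g-\bar g)/\nu$. In terms of the metric $g'$ and its connection, \eqref{eq flow} reads
\[
(\partial_t-\Delta')h=k_t/\nu+a_1(h)*h*\nabla^2h+a_2(h)*\nabla h*\nabla h+\nu\,a_3(h),
\]
with $|k_t/\nu|_{g'}\leq\sqrt n\rho$. Here $a_1$ and $a_2$ are universal smooth functions of $h$ near $0$. The function $a_3$ and its $h$-derivative are bounded in terms of $C_1$ and the curvature of $\bar g$. For small $\nu$, the metric $g'$ is $C^3$-close to the Euclidean metric on every ball of radius $3$.

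Let $\|h\|_*$ be the supremum, over all unit $g'$-balls $B$, of the parabolic $W_q^{2,1}$-norm of $h$ on $B\times[0,1]$. Since $q>n+2$, it controls $h$ and $\nabla h$ uniformly. Gaussian bounds and local parabolic $L^q$-estimates show that $(\partial_t-\Delta')^{-1}$, with zero initial data, maps uniformly local $L^q$ to this space with norm at most $C(n)$. The second and third terms on the right are quadratic in $\|h\|_*$. So if $\rho=\rho(n)$ is small, and then $\nu$ is small, the contraction principle gives a unique solution with $\|h\|_*\leq C(n)\rho$. We may arrange that
\[
\bar g/2\leq g_t\leq2\bar g,\qquad|\bar\nabla g_t|_{\bar g}\leq\nu^{-1/2}.
\]
Uniqueness gives invariance and the statement about restrictions. Differentiating the equation in space gives the higher bounds. This proves (a), apart from the inequality $g_t\geq\bar g$.

For any smooth function $f$, Bochner's formula and \eqref{eq flow} give
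\begin{equation}\label{eq parBoch}
\square|df|_g^2=-2\nu|\nabla^2f|^2-(k_t+\nu C_1g)(\nabla f,\nabla f)+2\langle df,d\,\square f\rangle.
\end{equation}
If $\square f=0$, then Kato's inequality shows that $(|df|^2+\delta)^{1/2}$ is a subsolution for all $\delta>0$. This proves (b).

Now apply \eqref{eq parBoch} at a point $x$, to a function $f$ that is independent of $t$ and linear in $\bar g$-normal coordinates at $x$. If $\xi=df(x)$, then $\bar\nabla^2f(x)=0$ and $|\bar\nabla^3f(x)|\leq C(\bar g)|\xi|$. So at $x$, the left-hand side is $(\square g^{-1})(\xi,\xi)+O(\nu|\xi|^2)$, and the last term is $O(\nu|\xi|^2)$. The constants do not involve $C_1$. For $C_1$ large in terms of $\bar g$, we conclude that
\[
\square g^{-1}\leq-g^{-1}k_t\,g^{-1}.
\]
The maximum principle gives $g_t^{-1}\leq\bar g^{-1}$, which completes (a). Contracting with $T\geq0$ and using the bound on $\bar\nabla g$, we also get
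\begin{equation}\label{eq trT}
\square(\sigma+\tr_gT)\leq-\langle T,k_t\rangle+C\sqrt\nu.
\end{equation}

Finally, write $m=\phi^2dv_g$ and $Y=W-2\nabla\log\phi$. Then
\[
-2\Ric_g+\mathcal L_Wg=-2\Ric_m+\mathcal L_Yg,\qquad\partial_t\sigma_t=\square\sigma_t+\nu\dv_m\nabla\sigma_t+\nu Y(\sigma_t).
\]
The terms involving $Y$ do not contribute to \eqref{eq var}, since $\lambda$ is invariant under equivariant diffeomorphisms. Hence
\[
\frac d{dt}\lambda(g_t,\sigma_t)=\int\bigl(2\nu|\Ric_m|^2-\langle\Ric_m,k_t+\nu C_1g\rangle-\square\sigma_t\bigr)m.
\]
Together with \eqref{eq trT} and $C_1\tr_g\Ric_m\leq|\Ric_m|^2+nC_1^2/4$, this proves (c).
\end{proof}

\subsection{Choosing the forcing}

Let $A>0$, $B\geq0$, and let $f\in C_c^\infty(M)$ be nonnegative. Put
\[
V(g,w)=\Av\bigl(A|dw|_g^2+B(w-f)^2\bigr).
\]
Let $\cW$ be the set of nonnegative functions in $C_c^\infty(M)$. If $B=0$, we may instead let $\cW$ be the set of cutoff functions.

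\begin{proposition}\label{prop control}
Let $\sigma$ and $T\geq0$ be smooth and invariant, with $\lambda(g_0,\sigma+\tr_{g_0}T)\geq0$, and let $\eps>0$. Suppose that there is an $\eta>0$ such that, for all $g\geq g_0$ and all weights $m$ with $\df_T(g,m)<\eta$, some $w\in\cW$ satisfies
\[
\int V(g,w)\,m\leq\eps/10 .
\]
Then there are a path of invariant metrics $g_t\geq g_0$, from $g_0$ to a metric $g_*$, and a function $w\in\cW$, such that
\[
\lambda(g_t,\sigma+\tr_{g_t}T)\geq-\eps\quad\text{for all }t,\qquad\lambda\bigl(g_*,\sigma+\tr_{g_*}T+V(g_*,w)\bigr)\geq-\eps.
\]
\end{proposition}
\begin{proof}
Fix $w_*\in\cW$, a number $C_*>2\max V(g_0,w_*)$, and an integer $N\geq3C_*/(\rho\eta)$. Put $\eps'=\eps/N$. We will construct metrics $g_t$ and invariant functions $v_t\geq0$, for $t\in[0,N]$, with $v_0=0$. They will have the property that
\[
\lambda_t:=\lambda(g_t,\sigma+\tr_{g_t}T+v_t)
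\]
satisfies
\begin{equation}\label{eq drop}
\lambda_t\geq\lambda_j-\tfrac45\eps'\qquad\text{for }t\in[j,j+1],\quad j=0,\dots,N-1.
\end{equation}

Consider one such interval, and let $\bar g=g_j\geq g_0$. Choose $s_0>0$ so small that
\[
|de^{s\bar\Delta}h|_{\bar g}\leq\sqrt2\,e^{s\bar\Delta}|dh|_{\bar g}\qquad\text{for all }h\in C_c^\infty(M)\text{ and }0\leq s\leq s_0.
\]
This is possible because $\Ric_{\bar g}$ is bounded below. A \emph{control} is a triple $z=(k,w,s)$, where $k$ is smooth and invariant with $0\leq k\leq\rho\bar g$, $w\in\cW$, and $0\leq s\leq s_0$. Put
\[
U_z=\frac2Ne^{s\bar\Delta}V(\bar g,w),\qquad J_z(g,m)=\int\bigl(\langle T-\Ric_m,k\rangle_g-U_z\bigr)m .
\]
The control $z_*=(0,w_*,0)$ always has $J_{z_*}\geq-C_*/N$. Given piecewise constant controls $z_t$, we let $g_t$ solve \eqref{eq flow}, and let $v_t$ solve $\square v=U_{z_t}$ starting from $v_j$. Fix $\nu$ so small that the last term in Lemma \ref{lem flow}(c) is at least $-\eps'/10$. The numbers $s_0$ and $\nu$ may be taken as small as we like.

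\medskip\noindent\emph{Step 1: a good control for each state.}
Let $g\in W^{2,q}$ be invariant, with $\bar g\leq g\leq2\bar g$. Let $\phi\in H^2$ be invariant and nonnegative, with $m=\phi^2dv_g$ of mass one. The tensor-valued density
\begin{equation}\label{eq rough}
\Ric_m\,m=\bigl(\phi^2\Ric_g-\nabla^2(\phi^2)+4\,d\phi\otimes d\phi\bigr)dv_g
\end{equation}
is integrable, so $\df_T(g,m)$ and $J_z(g,m)$ are defined. We claim that $J_z(g,m)>-\eps'/2$ for some control $z$.

Suppose that $\df_T(g,m)\geq\eta$. Let $k'$ be $\rho/2$ times the $g$-orthogonal projection onto the positive eigenspaces of $T-\Ric_m$, viewed as a bilinear form. Then $0\leq k'\leq\rho\bar g$ and $\int\langle T-\Ric_m,k'\rangle m\geq\rho\eta/2$. Smoothing $k'$ by the heat semigroup of $\bar g$ on tensors preserves the pointwise bounds. So some $z=(k,w_*,0)$ has $J_z\geq\rho\eta/3-C_*/N\geq0$.

Suppose instead that $\df_T(g,m)<\eta$. Write $m=\xi\,dv_{\bar g}$, and put
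\[
\xi^s=e^{s\bar\Delta}\xi,\qquad m^s=\xi^sdv_{\bar g},\qquad g^s=e^{s\bar\Delta}g.
\]
For $s>0$, $m^s$ is a weight, and $g^s$ is a smooth metric between $\bar g$ and $2\bar g$. Let $s\downarrow0$. Then $g^s\to g$ in $W^{2,q}$. Since $\sqrt\xi\in H^2$, we have $\xi\in W^{2,q'}$ for some $q'>1$, so $\xi^s\to\xi$ in $W^{2,1}$. Furthermore, $\sqrt{\xi^s}\to\sqrt\xi$ in $L^2$, and $|d\sqrt{\xi^s}|^2\leq e^{Cs}e^{s\bar\Delta}|d\sqrt\xi|^2$. So this convergence holds in $H^1$. By \eqref{eq rough}, $\df_T(g^s,m^s)\to\df_T(g,m)$.

For small $s$, the hypothesis therefore gives $w\in\cW$ with $\int V(g^s,w)m^s\leq\eps/10$. For $z=(0,w,s)$, symmetry of the heat semigroup gives
\[
-J_z(g,m)=\frac2N\int V(\bar g,w)\,m^s\leq\frac4N\int V(g^s,w)\,m^s\leq\frac25\eps'.
\]
This proves the claim.

\medskip\noindent\emph{Step 2: finitely many controls suffice.}
By Lemma \ref{lem flow}(a), there is an $L$, independent of the controls, such that the set of times with $\|g_t\|_{W^{2,q}}>L$ has measure at most $\eps/(10C_*)$. Consider a smooth pair $(g,m)$, with $m=\phi^2dv_g=e^{-\psi}dv_g$ a weight, such that
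\begin{equation}\label{eq states}
\bar g\leq g\leq2\bar g,\qquad\|g\|_{W^{2,q}}\leq L,\qquad\nu\int|\Ric_m|^2m\leq C_*/N.
\end{equation}
Let $I=\int|d\psi|^4m$. Integration by parts gives $I=\int\bigl(|d\psi|^2\Delta\psi+2\nabla^2\psi(\nabla\psi,\nabla\psi)\bigr)m$. Since $\nabla^2\psi=\Ric_m-\Ric_g$ and $q>n$, we obtain
\[
I\leq C\int|\nabla^2\psi|^2m\leq C\bigl(1+\|\Ric_g\|_{L^q}^2\|\phi\|_{H^1}^2\bigr)\leq C(1+\sqrt I),
\]
with constants independent of the pair. So $I$ and $\int|\nabla^2\psi|^2m$ are bounded. Hence $\|\phi\|_{H^2}\leq L'$ for a fixed $L'$.

The pairs $(g,\phi)$ of Step 1 with $\|g\|_{W^{2,q}}\leq L$ and $\|\phi\|_{H^2}\leq L'$ form a compact subset of $C^1\times H^1$. Each $J_z$ is continuous in that topology, as one sees from \eqref{eq rough} by integrating by parts once. By Step 1, there is a finite set $\mathcal Z$ of controls, containing $z_*$, such that $\max_{z\in\mathcal Z}J_z>-\eps'/2$ for all pairs satisfying \eqref{eq states}.

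\medskip\noindent\emph{Step 3: the path.}
Partition $[j,j+1]$ into short intervals. On each of them, use the control in $\mathcal Z$ that maximises $J_z(g_t,m_t)$ at the left endpoint, where $m_t$ is the ground state weight for $\lambda_t$. Since $\mathcal Z$ is finite, $g_t$ and $v_t$ are bounded and Lipschitz in $t$ in every $C^l$-norm, uniformly in the partition. The ground state depends continuously on these data. So the functions $t\mapsto J_z(g_t,m_t)$ are equicontinuous. For a fine partition, the control in use is therefore within $\eps'/10$ of the maximum at all times. Lemma \ref{lem flow}(c) gives
\[
\frac{d\lambda_t}{dt}\geq\nu\int|\Ric_{m_t}|^2m_t+\max_{z\in\mathcal Z}J_z(g_t,m_t)-\frac{\eps'}5.
\]
If $\|g_t\|_{W^{2,q}}\leq L$, then the right-hand side is at least $-7\eps'/10$. This follows from Step 2 if \eqref{eq states} holds, and from the bound on $J_{z_*}$ if it does not. At the remaining times it is at least $-C_*/N-\eps'/5$. By the choice of $L$, we obtain \eqref{eq drop}.

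Thus $\lambda_t\geq-4\eps/5$ on $[0,N]$. Since $v_t\geq0$, the first assertion follows, with $g_*=g_N$.

\medskip\noindent\emph{Step 4: the function $w$.}
Let $(k_t,w_t,s_t)$ be the control and $\bar g_t$ the background metric in use at time $t$. Compose the solution operators of the successive intervals, and put $Q_t=P_{N,t}\,e^{s_t\Delta_{\bar g_t}}$. These are equivariant Markov operators, so they commute with $\Av$. By Duhamel's formula and Lemma \ref{lem flow}(b),
\[
v_N=\frac2N\int_0^NQ_tV(\bar g_t,w_t)\,dt,\qquad|dQ_th|_{g_*}\leq\sqrt2\,Q_t|dh|_{\bar g_t}.
\]
Equivariant Markov operators do not increase $\sup\Av|h|$. So Duhamel's formula also shows that each interval contributes at most $C(\bar g,f)(\nu+s_0)$ to $\sup\Av|Q_tf^2-f^2|$. By choosing $\nu$ and $s_0$ small on each interval, we arrange that $2B\Av|Q_tf^2-f^2|\leq\eps/10$ for all $t$.

Set $p=\frac1N\int_0^NQ_t(w_t^2)\,dt$ and $\tilde p=\frac1N\int_0^NQ_t(f^2)\,dt$. The function $p$ is smooth, and either positive or identically zero. The Cauchy--Schwarz inequality gives
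\[
|d\sqrt p|_{g_*}^2\leq\frac2N\int_0^NQ_t|dw_t|_{\bar g_t}^2\,dt,\qquad(\sqrt p-\sqrt{\tilde p})^2\leq\frac1N\int_0^NQ_t(w_t-f)^2\,dt.
\]
Also, $(\sqrt{\tilde p}-f)^2\leq|\tilde p-f^2|$. Therefore $V(g_*,\sqrt p)\leq v_N+\eps/10$.

Choose $\chi_l\in C_c^\infty(M,[0,1])$ increasing to $1$, equal to $1$ on $\supp f$, with $|d\chi_l|\to0$ uniformly. Since $\Av(p)$ is bounded, $w=\chi_l\sqrt p$ satisfies $V(g_*,w)\leq v_N+\eps/5$ for large $l$. If $\cW$ is the set of cutoff functions, then $\Av(p)=1$, and $\Av(\chi_l^2p)\to1$ uniformly by Dini's theorem. In that case we divide $w$ by $\Av(w^2)^{1/2}$. This multiplies $\Av|dw|^2$ by at most $1+o(1)$, so the same bound holds for large $l$. Since $\lambda_N\geq-4\eps/5$, the second assertion follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm def}}\label{sec iter}

The group $G$ has finitely many orbits on the components of $M$. The stabiliser of a component is open in $G$, hence unimodular, and acts cocompactly on that component. We treat one component in each orbit, extend metrics by invariance, and extend functions by zero. So we may assume that $M$ is connected.

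For $j\geq1$, put
\[
\eps_j=2^{-j-2}\eps,\qquad B_j=2^jB,\qquad a_j=60nB_j/\eps_j.
\]
Apply Proposition \ref{prop control} with $\cW$ the set of cutoff functions, $T=\frac\eps{4n}g_0$, $A=a_1$ and $B=0$, and with $\sigma-\eps/4$ and $\eps/4$ in place of $\sigma$ and $\eps$. Its hypothesis holds by Lemma \ref{lem Reiter}. We obtain a path, parametrised by $[0,1]$, along which $\lambda(g_t,\sigma)\geq-\eps/2$. We also obtain a cutoff function $c$ with $\lambda(g_1,\sigma+a_1\Av|dc|_{g_1}^2)\geq-\eps/2$.

Put $w_1=\chi c$. Then $\Av|dw_1|^2=\chi^2\Av|dc|^2+|d\chi|^2$, and $a_1|d\chi|^2\leq\eps/4$. So the following holds for $j=1$:
\begin{equation}\label{eq ind}
\lambda\bigl(g_j,\sigma_j+a_j\Av|dw_j|_{g_j}^2\bigr)\geq-\frac{3\eps}4-\sum_{i<j}\eps_i,\qquad\sigma_j:=\sigma+\sum_{i<j}B_i\Av(w_{i+1}-w_i)^2.
\end{equation}

Suppose that \eqref{eq ind} holds for some $j$. Apply Proposition \ref{prop control} with initial metric $g_j$, with $\cW$ the set of nonnegative functions, and with
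\[
T=a_j\Av(dw_j\otimes dw_j),\qquad f=w_j,\qquad A=a_{j+1}.
\]
Use $B_j$ and $\eps_j$ in place of $B$ and $\eps$, and use $\sigma_j$ plus the negative constant on the right of \eqref{eq ind} in place of $\sigma$. The hypothesis holds by Lemma \ref{lem BL}, since $3nB_j/a_j=\eps_j/20$. We obtain a path from $g_j$ to a metric $g_{j+1}$, along which \eqref{eq ind} persists with a further loss of $\eps_j$. We also obtain $w_{j+1}$ with
\[
\lambda\Bigl(g_{j+1},\sigma_{j+1}+\Av\bigl(a_j|dw_j|^2+a_{j+1}|dw_{j+1}|^2\bigr)\Bigr)\geq-\frac{3\eps}4-\sum_{i\leq j}\eps_i.
\]
This implies \eqref{eq ind} for $j+1$.

On $[j,j+\frac12]$, follow the new path of metrics with $w_t=w_j$. On $[j+\frac12,j+1]$, keep the metric fixed and interpolate linearly from $w_j$ to $w_{j+1}$. Put $A_t=a_j$ for $t\in[j,j+1)$. We have $\sum_i\eps_i=\eps/4$ and
\[
(w_j-\chi c)^2\leq\sum_{i<j}2^i(w_{i+1}-w_i)^2.
\]
The theorem follows by convexity. \qed

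\section{The image of the assembly map}\label{sec main}

In this section $C^*(G)$ is the maximal group $C^*$-algebra. It suffices to prove Theorem \ref{thm main} in that case.

\subsection{A criterion}

\begin{proposition}\label{prop crit}
Suppose that $M/G$ is compact. Let $D_t$, for $t\geq1$, be Dirac-type operators for metrics $g_t$, acting on $\cE$ with norm continuous resolvents. Let $\chi\colon M\to[0,1]$ be smooth and invariant, with $|d\chi|_{g_t}\leq\delta_0/4$. Let $c$ be a cutoff function, and $w_t$ a continuous path of real functions in $C_c^\infty(M)$. Suppose that:
\begin{enumerate}
\item[(i)] $\|e_t(D_t+i)^{-1}\|\to0$ as $t\to\infty$, where $e_t=(\Av|dw_t|_{g_t}^2)^{1/2}$;
\item[(ii)] $D_t^2\geq1$ on the complement of
\[
U_t=\bigl\{x\in M;\ \chi(x)\in\{0,1\}\text{ and }\Av((w_t-\chi c)^2)(x)<1/100\bigr\}.
\]
\end{enumerate}
Then $[1+\chi\vartheta(D_t)\chi]$ is independent of $t$ and lies in the image of $\mu_G$.
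\end{proposition}
\begin{proof}
The function $\chi^2$ is adapted to every $D_t$, so the class is independent of $t$.

We first construct a proper $G$-space, by a variant of the construction in \cite{KS}. Let $\mathbb B$ be the closed unit ball in the real space $L^2(G)$, with the weak topology. Let $O=\{v\in\mathbb B;\ |v|>3/4\}$. This is an open subset, and $G$ acts properly on it. Indeed, suppose that $v_l\to v$ and $\gamma_lv_l\to v'$ in $\mathbb B$, with $\gamma_l\to\infty$. Then $v$ and $\gamma_l^{-1}v'$ are asymptotically orthogonal, so $|v|^2+|v'|^2\leq1$, and $v,v'$ cannot both lie in $O$.

Let $F$ and $F_t$ be the equivariant maps $M\to L^2(G)$ defined by $\chi c$ and $w_t$. Then $|F|=\chi$ and $|dF_t|=e_t$. The set
\[
Y=\{v\in\mathbb B;\ (v,F(x))\geq4/5\text{ for some }x\in M\}
\]
is the union of the translates of a compact subset of $O$. So it is closed in $O$ and cocompact. Define $\pi_t\colon M\to\mathbb B$ by $\pi_t=F_t/(|F_t|^2+1/100)^{1/2}$. Then $|d\pi_t|\leq10e_t$, and
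\begin{equation}\label{eq Ut}
\pi_t(U_t\cap\{\chi=1\})\subset Y,\qquad\pi_t(U_t\cap\{\chi=0\})\cap O=\emptyset.
\end{equation}

Call a function in $C_c(O)$ \emph{cylindrical} if it is a smooth function of finitely many continuous linear functionals. For any open $O'\subset O$, the cylindrical functions supported in $O'$ are dense in $C_0(O')$. For $\varphi\in C_0(O)$ we have $\varphi\circ\pi_t\in C_0(M)$, because $\pi_t(x)\to0$ weakly as $x\to\infty$. If $\varphi$ is cylindrical, then $|d(\varphi\circ\pi_t)|\leq C_\varphi e_t$. By (i) and Lemma \ref{lem cut}(a), the formula
\[
\alpha_t(f\otimes\varphi)=f(D_t)\,(\varphi\circ\pi_t)
\]
defines an equivariant asymptotic morphism from $\cS\otimes C_0(O)$ to $\cK(H)$, where $H=L^2(E)$. If $\varphi$ is supported in $O\setminus Y$, then $\varphi\circ\pi_t$ vanishes on $U_t$, by \eqref{eq Ut}. In that case $\alpha_t(f\otimes\varphi)\to0$, by (ii) and Lemma \ref{lem cut}(b). So $\alpha$ descends to $\cS\otimes C_0(Y)$, and defines $[\alpha]\in RK_*^G(\underline EG)$.

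To compute $\mu_G[\alpha]$, choose a cylindrical $\fc_0\geq0$ with $\Av(\fc_0^2)\geq1$ on $Y$. Put $\fc=\fc_0\,h(\Av(\fc_0^2))$, where $h\geq0$ is smooth, $h(y)=y^{-1/2}$ for $y\geq1$, and $yh(y)^2\leq1$ for all $y\geq 0$. Let $\fc_t=\fc\circ\pi_t$ and $\theta_t=\Av(\fc_t^2)$. By properness, the measure of $\{\gamma;\ \gamma^{-1}v\in\supp\fc_0\}$ is bounded independently of $v$. Hence
\begin{equation}\label{eq dtheta}
\Av|d\fc_t|^2\leq Ce_t^2,\qquad|d\theta_t|\leq Ce_t.
\end{equation}
Define $j_t\colon\cE\to H\otimes C^*(G)$ by $(j_ts)(\gamma)=\fc_t\cdot\gamma s$. Then $j_t^*j_t=\theta_t$, and $j_tj_t^*$ is given by the function $\gamma\mapsto\fc_t\cdot\gamma\fc_t$. So we may take $a_t$ in \eqref{eq mu} to be any symmetric family, in the sense stated there, that is asymptotic to $(\vartheta(D_t)\otimes1)j_tj_t^*$.

The operator $S'=(D_t\otimes1)j_t-j_tD_t$ satisfies $S'^*S'=\Av|d\fc_t|^2$. By \eqref{eq dtheta}, (i) and Lemma \ref{lem cut}(a), we may therefore take $a_t=j_t\vartheta(D_t)j_t^*$. By \eqref{eq Ut}, $\theta_t=\chi^2$ on $U_t$. So for large $t$, all convex combinations of $\theta_t$ and $\chi^2$ are adapted to $D_t$. Lemma \ref{lem cut}(d) gives
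\[
\pm\mu_G[\alpha]=[1+j_t\vartheta(D_t)j_t^*]=[1+\chi\vartheta(D_t)\chi].\qedhere
\]
\end{proof}

\subsection{Passing to a cocompact manifold}

\begin{lemma}\label{lem transplant}
There is a universal $\delta_1\in(0,\delta_0/4]$ with the following property. Let $D$ be a Dirac-type operator on $M$, with $D^2\geq1$ outside a closed, invariant, cocompact set $Z$. Let $\chi\colon M\to[0,1]$ be smooth, invariant and cocompactly supported, with $\chi=1$ on $Z$ and $|d\chi|\leq\delta_1$. Let $\hat D$ be a Dirac-type operator on a cocompact proper $G$-manifold $\hat M$. Suppose that an invariant neighbourhood of $\supp\chi$ is identified with an open subset of $\hat M$, compatibly with all structure. Then
\[
\ind_G^{\loc}(D)=[1+\chi\vartheta(\hat D)\chi].
\]
\end{lemma}
\begin{proof}
Let $S\colon\cE\to\hat\cE$ be multiplication by $\chi$. By Lemma \ref{lem cut}(d), with $J_0=1$ and $J_1=S$, the index equals $[1+S\vartheta(D)S^*]$. By Lemma \ref{lem cut}(a),
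\[
\|S\vartheta(D)S^*-\chi\vartheta(\hat D)\chi\|\leq C\delta_1,
\]
with $C$ universal. If $C\delta_1<1/5$, then the linear path between the two operators shows that the classes agree, by Lemma \ref{lem cut}(c).
\end{proof}

Since $M$ is complete, such functions $\chi$ exist with $|d\chi|$ as small as we like. Given $\chi$, choose a smooth, invariant, cocompactly supported $\varrho_0\colon M\to[0,1]$, equal to $1$ near $\supp\chi$, with $|d\varrho_0|\leq1$. Using a regular value of an invariant exhaustion function, choose an invariant cocompact domain with smooth boundary that contains $\supp\varrho_0$ in its interior. Let $\hat M$ be its double.

The Clifford module extends to $\hat M$ in the usual way: on the second copy, reverse the Clifford action and the grading, and glue by Clifford multiplication by the unit normal. We choose an invariant metric $\hat g$ and an invariant Clifford connection on $\hat M$ that agree with the given ones near $\supp\varrho_0$. Cocompactly supported objects on the first copy are extended by zero.

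\subsection{Proof of Theorem \ref{thm main}}

After rescaling, we may assume that $\kappa=2$.

\medskip\noindent\emph{Positive curvature at infinity.}
Choose $C_0\geq1$ with $\cR\geq-C_0$ on $M$, and put $B=400(C_0+n+2)$. Choose $\chi$ as in Lemma \ref{lem transplant}, with in addition $|d\chi|^2\leq10^{-4}/(nB)$. Form $\hat M$ as above.

The curvature of $\hat M$ away from $\supp\chi$ is not yet controlled. We correct this by a conformal change. Let $r_0=R_{\hat g}/4-\tau$ be the lowest eigenvalue of the curvature term on $\hat M$. Put $\varrho=\delta+(1-\delta)\varrho_0$, with $\delta>0$ so small that $\varrho^2r_0\geq-C_0$ on all of $\hat M$. Let $g_0=\varrho^{-2}\hat g$. For an invariant function $\phi_0$, write $\omega=-\log\varrho$ and $\phi=e^{(n-2)\omega/2}\phi_0$. The formula for the conformal change of scalar curvature gives
\[
\int_{\hat M/G}\bigl(4|d\phi_0|_{g_0}^2+R_{g_0}\phi_0^2\bigr)dv_{g_0}=\int_{\hat M/G}\Bigl(|2\,d\phi+\phi\,d\omega|_{\hat g}^2+\bigl(R_{\hat g}-(n-1)|d\omega|_{\hat g}^2\bigr)\phi^2\Bigr)dv_{\hat g}.
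\]
Since $\phi^2dv_{\hat g}=\varrho^2\phi_0^2dv_{g_0}$, we have $\lambda(g_0,\sigma)\geq0$ for $\sigma=\varrho^2R_{\hat g}-(n-1)|d\varrho|_{\hat g}^2$. The function
\[
r=\sigma/4-\varrho^2\tau=\varrho^2r_0-\tfrac{n-1}4|d\varrho|_{\hat g}^2
\]
is at least $-C_0-n$ everywhere, and at least $2$ on $\{0<\chi<1\}$.

Apply Theorem \ref{thm def} on $\hat M$, with $\eps=1$, and let $D_t=D_{g_t}$. By Lemma \ref{lem Lich}, $D_t^2\geq r-1/4$ for all $t\geq0$. So $\chi^2$ is adapted to every $D_t$. The operator $D_0$ agrees with $D$ near $\supp\chi$. By Lemma \ref{lem transplant} and homotopy invariance,
\[
\ind_G^{\loc}(D)=[1+\chi\vartheta(D_t)\chi]\qquad\text{for all }t\geq0.
\]
For $t\geq1$, Lemma \ref{lem Lich} gives the stronger bound
\[
D_t^2\geq r-\frac14+\frac{A_t}4e_t^2+\frac B4\Av\bigl((w_t-\chi c)^2\bigr).
\]
Since $A_t\to\infty$, condition (i) of Proposition \ref{prop crit} holds. By the choice of $B$, the right-hand side is at least $1$ outside $U_t$, so (ii) holds as well. The proposition gives the result.

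\medskip\noindent\emph{Callias-type operators.}
Choose $\chi$ as in Lemma \ref{lem transplant} and form $\hat M$. Let $\hat D$ be a Dirac-type operator on $\hat M$ that agrees with $\tilde D$ near $\supp\chi$. For $t\geq1$, put
\[
D_t=t^{-1/2}\hat D+t^{1/2}\varrho_0\Phi,\qquad g_t=t\hat g,\qquad w_t=\chi c,
\]
where $c$ is any cutoff function on $\hat M$. On $\{0<\chi<1\}$, which is the complement of $U_t$,
\[
D_t^2\geq\tilde D\Phi+\Phi\tilde D+t\Phi^2\geq2.
\]
Also, $e_t=t^{-1/2}e_1\to0$ uniformly. So Proposition \ref{prop crit} applies. By Lemma \ref{lem transplant}, the class it concerns is $\ind_G^{\loc}(D)$. \qed

\section{Realising classes, and rho invariants}\label{sec appl}

\subsection{Proof of Theorem \ref{thm real}}

Put $\mathcal A=C^*_{\red}(\Gamma)$. Choose a closed Riemann surface $\Sigma$ whose fundamental group maps onto $\Gamma$. Let $X\to\Sigma$ be the corresponding connected cover, and $\mathcal V=X\times_\Gamma\mathcal A$ the flat Mishchenko bundle. Let $L\to\Sigma$ be a holomorphic line bundle of large degree, with a metric of constant curvature. Let $D_X=\sqrt2(\bar\partial+\bar\partial^*)$ be the Dolbeault operator on $X$ twisted by $L$. Its Hilbert module consists of the $L^2$-forms on $\Sigma$ with values in $L\otimes\mathcal V$.

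By the Bochner--Kodaira formula, $\bar\partial\bar\partial^*$ is invertible on $(0,1)$-forms. So $0$ is isolated in the spectrum of $D_X$. The kernel projection $\Pi$ is compact, and its image $\cP=H^0(\Sigma,L\otimes\mathcal V)$ is a finitely generated projective module. For $y\in X$, evaluation defines an adjointable map $\ev_y\colon\cP\to L_y\otimes\mathcal A$, depending holomorphically on $y$. It is surjective, because the same vanishing argument applies to $L$ twisted by minus the image of $y$ in $\Sigma$. So $\cP$ has $\mathcal A$ as a direct summand. A given element of $K_0(\mathcal A)$ therefore equals $[q_+]-[q_-]$, for mutually orthogonal projections $q_\pm\in\End(\cP^N)$ and some $N$.

We claim that the Toeplitz operators
\[
\Pi\varphi\Pi=\int_\Sigma\varphi(y)\,\ev_y^*\ev_y\,dy,\qquad\varphi\in C^\infty(\Sigma),
\]
are dense in $\End(\cP)$. The argument is the classical one with Berezin symbols; compare \cite{BC}. Suppose that a continuous functional $\xi$ annihilates all of them. Then $\xi(\ev_y^*\ev_y)=0$ for all $y\in X$. In local holomorphic frames, $\xi(\ev_y^*\ev_z)$ is antiholomorphic in $y$ and holomorphic in $z$. Since $X$ is connected, it vanishes on all of $X\times X$. Replacing $z$ by its translates, we see that $\xi(\ev_y^*\,a\,\ev_z)=0$ for all $a\in\mathcal A$. Every $S\in\End(\cP)$ equals
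\[
\int_\Sigma\int_\Sigma\ev_y^*\,(\ev_yS\ev_z^*)\,\ev_z\,dy\,dz.
\]
So $\xi=0$, which proves the claim.

Now tensor $D_X$ and $\Pi$ with $\C^N$. Let $a_\pm=2q_\pm-\Pi$, which are invertible on $\cP^N$ and zero on its complement. By the claim, there are Hermitian $\varphi_\pm\in C^\infty(\Sigma,M_N(\C))$ with $\|\Pi\varphi_\pm\Pi-a_\pm\|\leq1/2$. For $s\in[0,1]$ and small $\eps>0$, the operators
\[
B_\pm^s=D_X+\eps\bigl((1-s)a_\pm+s\varphi_\pm\bigr)
\]
are invertible. Indeed, their compressions to the complement of $\cP^N$ have uniformly bounded inverses, and their Schur complements on $\cP^N$ are
\[
\eps\bigl(a_\pm+s(\Pi\varphi_\pm\Pi-a_\pm)\bigr)+O(\eps^2).
\]

Let $h\colon\R\to[0,1]$ be smooth, with $h(t)=0$ for $t\leq0$ and $h(t)=1$ for $t\geq1$. On $X\times\R$, put
\[
B^s(t)=(1-h(t))B_-^s+h(t)B_+^s,\qquad D^s=\begin{pmatrix}0&-\partial_t+B^s(t)\\ \partial_t+B^s(t)&0\end{pmatrix}.
\]
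Then $D^1$ is a Dirac-type operator. The operators $D^s$ form a continuous family of bounded perturbations of it, and $(D^s)^2$ is uniformly positive outside $X\times[0,1]$. The argument of Lemma \ref{lem cut}(b), with functions $\theta$ of $t$ alone, shows that the index of $D^s$ is defined for all $s$. It is independent of $s$.

The operator $D^0$ commutes with $\Pi$ and $q_\pm$. It is invertible on the complement of the image of $q_++q_-$. On the image of $q_\pm$, its even-to-odd part is the scalar operator $\partial_t\pm\eps(2h-1)$, which has index $\pm1$. Hence $\ind_\Gamma^{\loc}(D^1)=[q_+]-[q_-]$. \qed

\subsection{Proof of Corollary \ref{cor rho}}

Let $\Gamma=\pi_1(N)$, with classifying map $u\colon N\to B\Gamma$. Theorem 1.1 in \cite{MWXYZ} states that $u_*(\hat A_j(TN)\cap[N])=0$ in rational homology, for all $j$. There is a decomposition
\[
\Omega_*^{\mathrm{Spin}}(B\Gamma)\otimes\Q=\Omega_*^{\mathrm{fr}}(B\Gamma)\otimes\Omega_*^{\mathrm{Spin}}\otimes\Q,
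\]
and these homology classes are obtained by applying the $\hat A$-genus to the second factor. So a positive multiple $lN$ is spin bordant over $B\Gamma$ to a disjoint union of products $X_i\times Y_i$. Here the maps to $B\Gamma$ factor through $X_i$, and each $Y_i$ is a closed spin manifold of dimension divisible by four with $\hat A(Y_i)=0$. By \cite[Corollary B]{GL}, after increasing $l$ we may take the $Y_i$ to have positive scalar curvature. After shrinking $Y_i$, so do the products.

The Dirac operator on $X_i\times Y_i$ is $D_{X_i}\otimes\iota+1\otimes D_{Y_i}$, where $\iota$ is the grading on $Y_i$. It anticommutes with the unitary operator $1\otimes\iota\operatorname{sgn}(D_{Y_i})$. This remains true on the $\Gamma$-cover and after twisting by $\alpha$. So all three eta invariants of these products vanish.

Give the bordism $W$ a metric that is a product near its boundary, and attach cylinders. Let $x\in K_0(C^*_{\max}(\Gamma))$ be the localised index of the Dirac operator on the $\Gamma$-cover. Apply to $x$ the trace of the trivial representation, the von Neumann trace, and the normalised trace of $\alpha$. By the Atiyah--Patodi--Singer theorem and its $L^2$-version \cite{APS,Ram}, as in \cite{PS}, the results are
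\[
\int_W\hat A-\frac l2\eta(N),\qquad\int_W\hat A-\frac l2\eta_{(2)}(N),\qquad\int_W\hat A-\frac l2\frac{\eta_\alpha(N)}{\dim\alpha}.
\]
By Theorem \ref{thm main}, $x$ lies in the image of the maximal assembly map. Since $\Gamma$ is torsion-free, the domain of that map is $K_0(B\Gamma)$. The three traces agree on its image, by the Atiyah--Singer theorem and Atiyah's $L^2$-index theorem. So the three numbers are equal. \qed

\end{document}
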